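\documentclass{article}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prp}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[lem]{Remark}
\newtheorem*{problem}{Problem}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathcal{N}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title{Rigidity Theorems for Einstein Manifolds with a Volume Gap Independent of the Dimension\footnote{Key words: Einstein manifold, volume gap, Weyl tensor, Weitzenb\"ock formula, heat kernel, logarithmic Sobolev inequality}
\footnote{2020 Mathematics Subject Classification. Primary: 53C24, 53C25. Secondary: 53C21, 58J35, 58J65}}
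\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Anderson, an Einstein manifold whose volume is close enough to Bishop's upper bound is a round sphere. His proof uses compactness, and the admissible error is an unspecified function of the dimension. We combine the Weitzenb\"ock formulas for the Weyl tensor and for the Hessian of a caloric function to estimate the entropy of the heat kernel, with constants that do not involve the dimension. It follows that, for every $n$, a compact Einstein manifold with $Ric=(n-1)g$ and volume at least $\frac{749}{750}\Vol(S^n)$ is the unit sphere, and that a complete Ricci-flat manifold with asymptotic volume ratio at least $\frac{749}{750}$ is Euclidean.
\end{abstract}

\section{Introduction}

If $(M^n,g)$ is a compact Einstein manifold with $Ric=(n-1)g$, the orthogonal decomposition of its curvature tensor reduces to
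$$
R_{ijkl}=W_{ijkl}+g_{ik}g_{jl}-g_{il}g_{jk},
$$
so the Weyl tensor $W$ measures how far $M$ is from a space form. Many rigidity theorems say that $W$ vanishes as soon as it is small in a pointwise or integral norm (cf. \cite{BCDM,HV,Pol,Si}). Y. Dong, H. Lin and Y. Ren \cite{DLR} proved theorems of this kind for the Chern-Moser tensor of Sasakian manifolds. Their method is to turn a Weitzenb\"ock formula into a differential inequality for the norm of a curvature component, by means of a Kato inequality and an algebraic estimate of the cubic terms, and then to pass to a gap theorem through a Sobolev inequality.

The volume is a much weaker measure of the same deviation. Bishop's inequality gives $\Vol(M)\le\Vol(S^n)$. In 1990, M. T. Anderson \cite{An} found a number $\varepsilon(n)>0$ such that $\Vol(M)\ge(1-\varepsilon(n))\Vol(S^n)$ forces $M$ to be the unit sphere. He also showed that a complete Ricci-flat manifold $X^m$ is Euclidean if its asymptotic volume ratio
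$$
\nu(X)=\lim_{r\to\infty}\frac{\Vol B(x,r)}{b_mr^m},\qquad b_m=\Vol\big(B^{\mathbb R^m}(0,1)\big),
$$
is at least $1-\varepsilon(m)$. This second gap is the basis of the regularity theory of noncollapsed Einstein metrics.

Both results are proved by contradiction and give no value for the constant; see \cite{HM} for a discussion of the problem of determining it. More is known in dimension four (cf. \cite{CN,Gu,KP}). For K\"ahler manifolds, where the model is $\mathbb{CP}^n$, the sharp gap was recently obtained by C. Li, M. Miao and K. Zhang \cite{LMZ}, and it stays bounded away from zero as $n\to\infty$. For general Einstein metrics we know of no explicit value in dimensions $n\ge5$, and of no earlier result which prevents $\varepsilon(n)$ from tending to zero.

This paper is concerned with the following two questions.
\begin{problem}\mbox{}\par
\begin{enumerate}[(i)]
\item Is the volume gap between Euclidean space and the other complete Ricci-flat manifolds bounded below independently of the dimension? \label{p1}
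\item Is the same true of the gap between the round sphere and the other compact Einstein manifolds of positive scalar curvature? \label{p2}
\end{enumerate}
\end{problem}

We follow the scheme of \cite{DLR}, with two changes. The differential inequality for $|W|$ is used to show that the curvature, averaged against the heat kernel, persists for a definite time. The Sobolev inequality is replaced by the sharp logarithmic Sobolev inequality, whose constant is the volume ratio. What connects the two is a second Weitzenb\"ock formula, for the Hessian of a solution $v$ of the heat equation. The non-symmetric part of $\nabla^3v$ is a curvature term, and it forces the heat kernel to lose a definite amount of entropy. Both questions then have an affirmative answer:
\begin{enumerate}
\item For Problem \eqref{p1}, a complete Ricci-flat manifold with $\nu\ge\frac{749}{750}$ is Euclidean. The same number serves as the threshold in the $\varepsilon$-regularity theorem for Einstein metrics (Section \ref{s4});
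\item For Problem \eqref{p2}, a compact Einstein manifold with $Ric=(n-1)g$ and $\Vol(M)\ge\frac{749}{750}\Vol(S^n)$ is the unit sphere (Section \ref{s5}).
\end{enumerate}
Neither statement has a hypothesis on the Weyl tensor or on the topology. We do not determine the best constant. In Problem \eqref{p2}, products of spheres show that $\frac{749}{750}$ cannot be replaced by a number below $\sqrt{2/e}\approx0.858$.

Several ingredients come from earlier work. The entropy of the heat kernel was related to the volume ratio by L. Ni \cite{Ni}, and to curvature bounds, through compactness, by H.-J. Hein and A. Naber \cite{HN}. Its heat equation in the base point is taken from R. Bamler \cite{Ba}. Hessians of almost linear functions are controlled by entropy in \cite{CJN}, and Bochner formulas along Brownian paths are studied in \cite{HaN}. The new step is Proposition \ref{fisher}, which adds a curvature term with an absolute constant to the reverse Poincar\'e inequality of \cite{BGL}.

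\section{Einstein Manifolds and Heat Kernels}

In this section we fix the notation and collect the estimates to be used later. Manifolds are connected, and components refer to orthonormal frames, with $R_{ijij}$ the sectional curvature. An algebraic curvature tensor $R$ acts on $2$-forms and on symmetric $2$-tensors by
$$
(\hat R\omega)_{ij}=\tfrac12R_{ijkl}\omega_{kl},\qquad(\mathring Rh)_{ij}=R_{ikjl}h_{kl}.
$$
For curvature tensors and their derivatives we use the normalization $|R|^2=\frac14\sum R_{ijkl}^2$. Then $\tr\hat R^2=|R|^2$, and $\tr\mathring R^2=3|R|^2$ by the first Bianchi identity. All other tensors carry the usual norm. For a vector $\xi$, let $R(\xi)$ be the $3$-tensor $R_{ijkl}\xi_l$.

As in \cite{DLR,Hu}, the cubic terms are estimated by pairing $R$ with a quadratic expression and computing the norm of the latter.

\begin{lem}\label{alg}
In every dimension,
\begin{gather}
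\la\mathring Rh,h\ra\le\sqrt2\,|R||h|^2,\label{a1}\\
3\tr\hat R^3+\tr\mathring R^3\le6|R|^3,\label{a2}\\
|R(\xi)|^2\le2|R|^2|\xi|^2,\qquad\sum_l|R(e_l)|^2=4|R|^2.\label{a3}
\end{gather}
\end{lem}

\begin{proof}
Let $\sigma$ and $\mu$ be the largest eigenvalues of $\mathring R$ and $\hat R$. Choose eigenvectors $h=\mathrm{diag}(h_i)$ and $\omega$ with $\sum h_i^2=\sum_{i<j}\omega_{ij}^2=1$. Let $D$ be the diagonal operator on $\Lambda^2$ with entries $2h_ih_j$, $i<j$. Then $\sigma=\la\hat R,D\ra$ and $|D|^2=2-2\sum h_i^4\le2$, which gives \eqref{a1}.

Put $x=\max_{i<j}h_ih_j$, so that $\sum h_i^4\ge2x^2$. We have
$$
|D+\omega\otimes\omega|^2\le(2-4x^2)+4x+1\le4.
$$
Hence $\sigma+\mu=\la\hat R,D+\omega\otimes\omega\ra\le2|R|$. The left side of \eqref{a2} is at most $3(\mu+\sigma)|R|^2$, and \eqref{a2} follows.

Finally, $4|R|^2\ge\sum R_{ijk1}^2+\sum R_{ij1l}^2=2|R(e_1)|^2$. The identity in \eqref{a3} is the definition of the norm.
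\end{proof}

We write $p_t(y,z)$ for the heat kernel, $P_t=e^{t\triangle}$ for the heat semigroup, $Z_s$ for the Brownian motion with generator $\triangle$, and $\E_y$ for the expectation when $Z_0=y$. Put $L=\partial_s+\triangle$. If $F$ is smooth and $\varsigma$ is a bounded stopping time before which $Z$ stays in a compact set, It\^o's formula gives
\begin{align}
\E_yF(Z_\varsigma,\varsigma)=F(y,0)+\E_y\int_0^\varsigma LF(Z_s,s)\,ds.\label{ito}
\end{align}
The same holds for tensors, after parallel transport along the path (cf. \cite{Hsu}). By \emph{localization} we mean applying \eqref{ito} with the exit times of an exhaustion and passing to the limit.

\begin{lem}\label{mean}
Let $(M,g)$ be a complete Einstein manifold of dimension at least $4$, with $Ric=\lambda g$ and $0<K=\sup|W|<\infty$. Assume that $\lambda=0$, or that $\lambda>0$ and $M$ is compact. Then
\begin{align}
P_t(|W|^2)\ge e^{-(12K-4\lambda)t}\,|W|^2.\label{a4}
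\end{align}
\end{lem}

\begin{proof}
The Weitzenb\"ock formula for the Weyl tensor of an Einstein metric (cf. \cite{HV,Hu}) is
$$
\triangle W_{ijkl}=2\lambda W_{ijkl}-W_{ijpq}W_{klpq}-2W_{ipkq}W_{jplq}+2W_{iplq}W_{jpkq}.
$$
We have $W_{ijkl}W_{ijpq}W_{klpq}=8\tr\hat W^3$. The operator $a_{jl}\mapsto W_{ijkl}a_{jl}$ on $2$-tensors equals $\mathring W\oplus\hat W$, so $W_{ijkl}W_{ipkq}W_{jplq}=\tr\mathring W^3+\tr\hat W^3$. Together with \eqref{a2}, this yields
\begin{align*}
\tfrac12\triangle|W|^2&=|\nabla W|^2+2\lambda|W|^2-3\tr\hat W^3-\tr\mathring W^3\\
&\ge|\nabla W|^2-(6K-2\lambda)|W|^2.
\end{align*}
Note that $6K-2\lambda\ge0$; in the compact case this follows by evaluating at a maximum of $|W|$. By Kato's inequality, the bounded function $w=(|W|^2+\epsilon)^{1/2}$ satisfies $\triangle w\ge-(6K-2\lambda)w$. Since $M$ is stochastically complete, localization gives $P_tw\ge e^{-(6K-2\lambda)t}w$. Now let $\epsilon\to0$ and use the Cauchy-Schwarz inequality.
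\end{proof}

The two problems will be treated together on the following spaces.

\begin{dfn}\label{adm}
A pair $(X^m,\kappa)$ is called \emph{admissible} in either of these cases:
\begin{enumerate}[(A)]
\item $X$ is a complete non-flat Ricci-flat manifold with bounded curvature and $\nu(X)>0$, and $\kappa$ is the constant $\sup|Rm|$;
\item $X=(0,\infty)\times M$ with the metric $dr^2+r^2g$, where $M^n$ is compact, $n=m-1\ge4$, $Ric=(n-1)g$ and $K=\max|W|>0$; and $\kappa=K/r^2$.
\end{enumerate}
\end{dfn}

In case (B) the cone is Ricci-flat and $\nu(X)=\Vol(M)/\Vol(S^n)$. Its curvature vanishes whenever one argument is $\partial_r$, and $|Rm|=|W|/r^2$. Moreover $\triangle r^{-2}=-2(m-4)r^{-4}$. So in both cases
\begin{align}
|Rm|\le\kappa,\qquad\triangle\kappa\le0,\qquad Rm(\nabla\kappa)=0.\label{kappa}
\end{align}

The metric completion of an admissible space is an $RCD^*(0,m)$ space; for the cone this is a theorem of Ketterer \cite{Ke}. The vertex has zero capacity, so it has no effect on $P_t$ and is never reached by $Z$. We may therefore use the following known facts, in which $\nu=\nu(X)$ and $d=d(y,z)$.

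\begin{lem}\label{facts}
Let $(X^m,\kappa)$ be admissible.
\begin{enumerate}[(1)]
\item {\rm(\cite{JLZ})} $P_t1=1$ and $p_t+t|\partial_tp_t|\le Ct^{-m/2}e^{-d^2/Ct}$ for some $C=C(X)$.
\item {\rm(\cite{AGMR,AGS})} $|\nabla P_t\varphi|\le(2t)^{-1/2}\sup|\varphi|$ for bounded measurable $\varphi$.
\item {\rm(Volume and Laplacian comparison, cf. \cite{Gi})} $\Vol B(y,r)\le b_mr^m$ and $\int d^2p_t(y,z)\,dz\le2mt$.
\item {\rm(\cite{Ji,LY})} $|\nabla_z\log p_t|^2-\partial_t\log p_t\le m/2t$.
\item {\rm(\cite{BKT})} If $u\in W^{1,2}(X)$ and $\int u^2=1$, then
$$
\int u^2\log u^2\le\frac m2\log\Big(\frac{2\nu^{-2/m}}{\pi em}\int|\nabla u|^2\Big).
$$
\end{enumerate}
\end{lem}

The Nash entropy, and the Fisher information with respect to the base point, are
\begin{align*}
\N(y,t)&=-\int p_t(y,z)\log p_t(y,z)\,dz-\frac m2\log(4\pi et),\\
I(y,t)&=\int\frac{|\nabla_yp_t(y,z)|^2}{p_t(y,z)}\,dz.
\end{align*}

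\begin{lem}[cf. \cite{Ni}]\label{ent}
On an admissible space, $\log\nu\le\N\le0$.
\end{lem}

\begin{proof}
Integrating (4) against $p_t$ and using (1), we get $\int|\nabla_z\sqrt{p_t}|^2\le m/8t$. The lower bound is then (5) with $u=\sqrt{p_t}$. By Jensen's inequality and (3),
$$
-\int p_t\log p_t\le\frac1{4t}\int d^2p_t+\log\int e^{-d^2/4t}\le\frac m2+\frac m2\log(4\pi t),
$$
which is the upper bound.
\end{proof}

\section{A General Gap Theorem for Ricci-Flat Spaces}

In this section $(X^m,\kappa)$ is admissible. We bound $\log(1/\nu)$ from below by a heat kernel average of the curvature. The estimate will be applied to the two cases of Definition \ref{adm} in the next two sections. We begin with a differential inequality for Hessians.

\begin{lem}\label{hess}
Let $v$ solve $Lv=0$ on $X\times[0,t)$. Put
$$
H=\nabla^2v,\qquad\ell=t-s,\qquad\alpha=\frac1{\ell^2}+\frac{2\sqrt2\,\kappa}{\ell}.
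$$
Then
\begin{align}
L\Big(\frac{|H|^2}{\alpha}\Big)\ge\frac23\,\frac{|Rm(\nabla v)|^2}{\alpha}-2\ell|H|^2.\label{b1}
\end{align}
\end{lem}

\begin{proof}
Since $X$ is Ricci-flat, $LH=-2\mathring RH$. By \eqref{a1} and \eqref{kappa},
\begin{align}
L|H|^2\ge2|\nabla H|^2-4\sqrt2\,\kappa|H|^2.\label{b2}
\end{align}
Fix a point, and put $e=\nabla\kappa/|\nabla\kappa|$ if $\nabla\kappa\ne0$ and $e=0$ otherwise. Write $v_{kij}=\nabla_kH_{ij}$, with all indices running over an orthonormal basis of $e^\perp$. As $v_{kij}$ is symmetric in $i,j$,
$$
3\sum v_{kij}^2-\sum(v_{kij}-v_{ikj})^2=\frac13\sum(v_{kij}+v_{ijk}+v_{jki})^2\ge0.
$$
By the Ricci identity and $Rm(e)=0$, the second sum on the left is $|Rm(\nabla v)|^2$. Therefore
\begin{align}
|\nabla H|^2\ge|\nabla_eH|^2+\tfrac13|Rm(\nabla v)|^2.\label{b3}
\end{align}
Next,
$$
L\Big(\frac{|H|^2}\alpha\Big)=\frac{L|H|^2}\alpha-\frac{|H|^2L\alpha}{\alpha^2}+\frac{2|H|^2|\nabla\alpha|^2}{\alpha^3}-\frac{2\la\nabla\alpha,\nabla|H|^2\ra}{\alpha^2}.
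$$
Since $\nabla\alpha$ is a multiple of $e$, the last term is at least
$$
-\frac{2|\nabla_eH|^2}{\alpha}-\frac{2|H|^2|\nabla\alpha|^2}{\alpha^3}.
$$
Using \eqref{b2} and \eqref{b3}, we obtain
$$
L\Big(\frac{|H|^2}\alpha\Big)\ge\frac23\,\frac{|Rm(\nabla v)|^2}\alpha-\frac{L\alpha+4\sqrt2\,\kappa\alpha}{\alpha^2}\,|H|^2.
$$
Finally, $\triangle\kappa\le0$ gives
$$
L\alpha+4\sqrt2\,\kappa\alpha\le\frac2{\ell^3}+\frac{6\sqrt2\,\kappa}{\ell^2}+\frac{16\kappa^2}\ell\le2\ell\alpha^2.\qedhere
$$
\end{proof}

On $\mathbb R^m$ the Fisher information equals $m/2t$. The next result shows that curvature lowers it, at a rate that does not depend on $m$.

\begin{prp}\label{fisher}
For all $y\in X$ and $t>0$,
\begin{align}
\frac m{2t}-I(y,t)\ge\frac4{5t^2}\,\E_y\int_0^t\frac{(t-s)^2\,|Rm|^2(Z_s)}{\big(1+\sqrt2\,(t-s)\kappa(Z_s)\big)^2}\,ds.\label{b4}
\end{align}
\end{prp}

\begin{proof}
Let $\varphi$ be bounded and measurable, and put $v(\cdot,s)=P_{t-s}\varphi$. We keep the notation of Lemma \ref{hess} and evaluate all quantities at $(Z_s,s)$, where $Z_0=y$. Write $V_s=\nabla v(Z_s,s)$. Fix $\xi\in T_yX$ and let $\xi_s$ be its parallel transport along the path.

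\emph{Step 1.} By Lemma \ref{facts}(2), $v$ and $\nabla v$ are bounded on $X\times[0,s']$ for each $s'<t$. Since $Ric=0$,
$$
Lv^2=2|\nabla v|^2,\qquad L\nabla v=0,\qquad L|\nabla v|^2=2|H|^2.
$$
Localization gives, for $s<t$,
$$
\E\la V_s,\xi_s\ra=\la V_0,\xi\ra,\qquad\E|V_s|^2=|V_0|^2+2\int_0^s\E|H|^2.
$$
It also gives $2\int_0^s\E|V|^2\le\E\,v(Z_s,s)^2\le P_t(\varphi^2)(y)$. Put
$$
J=\int_0^t\ell\,\E|H|^2\,ds,\qquad U=\int_0^t\E|V_s-\xi_s|^2\,ds.
$$
Then $U=t|V_0-\xi|^2+2J$, and
\begin{align}
P_t(\varphi^2)(y)\ge2t|V_0|^2+4J=4t\la V_0,\xi\ra-2t|\xi|^2+2U.\label{b5}
\end{align}
In particular $J<\infty$.

\emph{Step 2.} We claim that $|H|^2/\alpha$ is bounded on $X\times[0,s']$. In case (A), $X$ has bounded geometry. Interior estimates for the bounded solution $\nabla v$ of $L\nabla v=0$ therefore bound $H$. In case (B), the geometry is bounded at the scale $\min\{r,1\}$, and the same estimates give $|H|\le C(1+r^{-1})$. Since $\alpha\ge c(1+r^{-2})$ in that case, the claim follows.

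We may thus apply localization to \eqref{b1}. As $\alpha\ge\ell^{-2}$, we get
$$
\frac23\,\E\int_0^{s'}\frac{|Rm(V_s)|^2}\alpha\,ds\le2J+(t-s')^2\,\E|H|^2(Z_{s'},s').
$$
Because $J<\infty$, the last term tends to zero along some sequence $s'\to t$. Hence
\begin{align}
\frac23\,\E\int_0^t\frac{|Rm(V_s)|^2}\alpha\,ds\le2J\le U.\label{b6}
\end{align}

\emph{Step 3.} By \eqref{a3} and \eqref{kappa}, $|Rm(\xi_s)|\le|Rm(V_s)|+\sqrt2\,\kappa|V_s-\xi_s|$. So
$$
|Rm(\xi_s)|^2\le(\alpha+2\kappa^2)\Big(\frac{|Rm(V_s)|^2}\alpha+|V_s-\xi_s|^2\Big),
$$
and $\alpha+2\kappa^2=\ell^{-2}(1+\sqrt2\,\ell\kappa)^2$. Integrating and using \eqref{b6}, we find
$$
G(\xi):=\E\int_0^t\frac{\ell^2|Rm(\xi_s)|^2}{(1+\sqrt2\,\ell\kappa)^2}\,ds\le\frac32U+U.
$$
The quantity $G(\xi)$ does not depend on $\varphi$, and \eqref{b5} becomes
\begin{align}
P_t(\varphi^2)(y)\ge4t\la\nabla P_t\varphi(y),\xi\ra-2t|\xi|^2+\tfrac45G(\xi).\label{b7}
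\end{align}

\emph{Step 4.} Let $u(z)=2t\la\nabla_y\log p_t(y,z),\xi\ra$, and take $\varphi=u\,1_{\{|u|\le j\}}$. Interior estimates and Lemma \ref{facts}(1) allow us to differentiate $P_t\varphi$ under the integral sign. This gives $2t\la\nabla P_t\varphi(y),\xi\ra=P_t(\varphi^2)(y)$. Substituting in \eqref{b7} and letting $j\to\infty$, we obtain
$$
4t^2\int\la\nabla_y\log p_t,\xi\ra^2\,p_t\,dz\le2t|\xi|^2-\tfrac45G(\xi).
$$
Summing over an orthonormal basis of $T_yX$ and using \eqref{a3} proves \eqref{b4}.
\end{proof}

\begin{thm}\label{gap}
Let $(X^m,\kappa)$ be admissible. For every $x\in X$ and $T>0$,
\begin{align}
\log\frac1{\nu(X)}\ge\frac4{5T}\int_0^T\tau(T-\tau)\,\E_x\bigg[\frac{|Rm|^2(Z_\tau)}{\big(1+\sqrt2\,(T-\tau)\kappa(Z_\tau)\big)^2}\bigg]d\tau.\label{b8}
\end{align}
\end{thm}

\begin{proof}
For fixed $z$, the function $u(y,s)=p_{T-s}(y,z)$ satisfies $L(u\log u)=|\nabla u|^2/u$. Let $\varsigma$ be the minimum of a time $S<T$ and the exit time from a relatively compact domain containing $x$. Apply \eqref{ito} to $u\log u$ and integrate in $z$. This is permitted by Lemma \ref{facts}(1) and the positivity of $|\nabla u|^2/u$. The result is
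$$
\E_x\int_0^\varsigma\Big(\frac m{2(T-s)}-I(Z_s,T-s)\Big)ds=\E_x\N(Z_\varsigma,T-\varsigma)-\N(x,T).
$$
By Lemma \ref{ent}, the right side is at most $\log(1/\nu)$. By Proposition \ref{fisher}, the integrand on the left is nonnegative, so we may let $\varsigma$ increase to $T$.

Denote by $w(\tau)$ the expectation in \eqref{b8}. Inequality \eqref{b4} and the Markov property give
\begin{align*}
\log\frac1\nu&\ge\frac45\int_0^T\frac{ds}{(T-s)^2}\int_s^T(T-\tau)^2w(\tau)\,d\tau\\
&=\frac45\int_0^T\Big(\frac1{T-\tau}-\frac1T\Big)(T-\tau)^2w(\tau)\,d\tau,
\end{align*}
which is \eqref{b8}.
\end{proof}

\begin{cor}\label{num}
Let $(X^m,\kappa)$ be admissible. Suppose that for some $x\in X$ and $c>0$,
\begin{align}
\E_x\bigg[\frac{|Rm|^2(Z_\tau)}{(1+b\,\kappa(Z_\tau))^2}\bigg]\ge\frac{c\,e^{-12\tau}}{(1+b)^2}\qquad\mbox{for all }b,\tau\ge0.\label{b9}
\end{align}
Then $\log(1/\nu(X))\ge c/740$.
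\end{cor}

\begin{proof}
Take $T=\frac13$ in \eqref{b8}. We have $(1+\frac{\sqrt2}3)^2<\frac{13}6$ and, since $e^4<55$,
$$
\int_0^{1/3}\tau\big(\tfrac13-\tau\big)e^{-12\tau}d\tau=\frac{2+6e^{-4}}{1728}>\frac{116}{55\cdot1728}.
$$
Hence
$$
\log\frac1\nu\ge c\cdot\frac{12}5\cdot\frac6{13}\cdot\frac{116}{55\cdot1728}=\frac{29c}{21450}>\frac c{740}.\qedhere
$$
\end{proof}

For later use, we note that
\begin{align}
e^{-1/740}<\frac{740}{741}<\frac{749}{750}.\label{b10}
\end{align}

\section{Rigidity Theorems of Euclidean Spaces}\label{s4}

In this section we answer Problem \eqref{p1}. When the curvature is bounded, Corollary \ref{num} applies directly. The general case is reduced to this one by the blow-up argument of \cite{An}, which does not change the constant. It rests on the following standard lemma, whose short proof we include.

\begin{lem}\label{pick}
Let $f\ge0$ be continuous on a complete Riemannian manifold, let $f(x)>0$ and let $A>0$. Then there is a point $y$ with
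$$
d(x,y)\le2Af(x)^{-1/2},\qquad f(y)\ge f(x),\qquad f\le4f(y)\ \mbox{ on }B\big(y,Af(y)^{-1/2}\big).
$$
\end{lem}

\begin{proof}
Start at $x$. If the last condition fails, move to a point of that ball where $f$ is more than four times as large, and repeat. The steps have total length at most $2Af(x)^{-1/2}$. Since $f$ is bounded on bounded sets, the process stops.
\end{proof}

\begin{thm}\label{flat}
Let $X^m$ be a complete Ricci-flat manifold of any dimension. Assume that
$$
\nu(X)\ge\frac{749}{750}.
$$
Then $X$ is isometric to $\mathbb R^m$.
\end{thm}

\begin{proof}
A complete flat manifold with $\nu>0$ is Euclidean. Suppose therefore that $X$ is not flat, so that $m\ge4$.

Assume first that the curvature is bounded, and rescale so that $\kappa=\sup|Rm|=1$. Lemma \ref{mean} with $\lambda=0$ and $K=1$ gives \eqref{b9} at every point $x$ where $Rm\ne0$, with $c=|Rm|^2(x)$. Letting $c\to1$ in Corollary \ref{num}, we get $\nu(X)\le e^{-1/740}$. By \eqref{b10}, this contradicts the hypothesis.

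In general, apply Lemma \ref{pick} to $f=|Rm|$ with $A=j$, and obtain points $y_j$. For the metrics $f(y_j)g$ we have $|Rm|(y_j)=1$ and $|Rm|\le4$ on $B(y_j,j)$. By the Bishop-Gromov inequality, every ball of radius $r$ has volume at least $\nu(X)b_mr^m$. The injectivity radius estimate of \cite{CGT} and elliptic regularity then give a subsequence converging smoothly in the pointed sense. The limit is complete, Ricci-flat and non-flat. It has bounded curvature, and its volume ratio is at least $\nu(X)$. This was excluded above.
\end{proof}

As a consequence, the volume threshold in Anderson's regularity theorem can be taken to be the same in all dimensions.

\begin{cor}
For each $m$ there is $\delta=\delta(m)>0$ with the following property. Let $X^m$ be a complete Einstein manifold with $|Ric|\le\delta r^{-2}$. Assume that
$$
\Vol B(x,r)\ge\frac{749}{750}\,b_mr^m.
$$
Then $|Rm|(x)\le\delta^{-1}r^{-2}$.
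\end{cor}

\begin{proof}
Otherwise there are counterexamples $(X_j,x_j)$ with $r=1$ and $\delta_j\to0$. Lemma \ref{pick} with $f=|Rm|$ and $A=\delta_j^{-1/4}$ gives points $y_j$ with $d(x_j,y_j)\le2\delta_j^{1/4}$ and $|Rm|(y_j)\to\infty$. By the Bishop-Gromov inequality,
$$
\Vol B(y_j,s)\ge\Big(\frac{749}{750}-o(1)\Big)b_ms^m\qquad\mbox{uniformly for }s\le1.
$$
Rescaling at $y_j$ as in the previous proof, we obtain a complete non-flat Ricci-flat limit with $\nu\ge\frac{749}{750}$. This contradicts Theorem \ref{flat}.
\end{proof}

\section{Rigidity Theorems of Round Spheres}\label{s5}

In this section we answer Problem \eqref{p2} by applying Corollary \ref{num} to the cone over $M$. The curvature of the cone decays in the radial direction at a rate proportional to $n$. This loss is cancelled exactly by the term $4\lambda$ in \eqref{a4}.

\begin{lem}\label{cone}
Let $(X,\kappa)$ be as in case {\rm(B)} of Definition \ref{adm}. Let $x=(\sqrt K,\theta)$, where $\theta\in M$ is a point with $|W|(\theta)=K$. Then \eqref{b9} holds with $c=1$.
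\end{lem}

\begin{proof}
Put $\lambda=n-1=m-2$, and note that $\kappa(x)=1$. The Laplacian of the cone is $\partial_r^2+\frac{m-1}r\partial_r+r^{-2}\triangle_M$. Hence its Brownian motion is the skew product
$$
Z_\tau=(r_\tau,\Theta_{A_\tau}),\qquad A_\tau=\int_0^\tau r_s^{-2}\,ds,
$$
where $\Theta$ is a Brownian motion on $M$, started at $\theta$ and independent of the radial process (cf. \cite{Hsu}). Write $\kappa_\tau=\kappa(Z_\tau)$. Since $|Rm|=\kappa|W|/K$, conditioning on the radial process and using Lemma \ref{mean} on $M$ gives
$$
\E_x\bigg[\frac{|Rm|^2(Z_\tau)}{(1+b\kappa_\tau)^2}\bigg]\ge\E_x\exp\Big(2\log\kappa_\tau-2\log(1+b\kappa_\tau)-(12K-4\lambda)A_\tau\Big).
$$

We estimate the mean of the exponent. As $\kappa$ is positive and superharmonic, $\E_x\kappa_s\le1$. Thus
$$
K\,\E_xA_\tau\le\tau,\qquad\E_x\log(1+b\kappa_\tau)\le\log(1+b).
$$
Furthermore $\triangle\log\kappa=-2\lambda r^{-2}$ and $|\nabla\log\kappa|^2=4r^{-2}$. Since $\E_xA_\tau<\infty$, the martingale part of $\log\kappa_\tau$ is square integrable, and therefore
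$$
\E_x\log\kappa_\tau=-2\lambda\,\E_xA_\tau.
$$
The terms containing $\lambda$ cancel, so the mean of the exponent is at least $-12\tau-2\log(1+b)$. Jensen's inequality completes the proof.
\end{proof}

\begin{thm}\label{sphere}
Let $(M^n,g)$ be a compact Einstein manifold of any dimension $n\ge2$, with $Ric=(n-1)g$. Assume that
$$
\Vol(M,g)\ge\frac{749}{750}\,\Vol(S^n).
$$
Then $(M,g)$ is isometric to the unit sphere $S^n$.
\end{thm}

\begin{proof}
If $n\ge4$ and $W\not\equiv0$, then Lemma \ref{cone} and Corollary \ref{num} give
$$
\frac{\Vol(M)}{\Vol(S^n)}=\nu(X)\le e^{-1/740},
$$
which is impossible by \eqref{b10}. Hence $M$ has constant curvature one, so $M=S^n/\Gamma$. The volume bound forces $\Gamma$ to be trivial.
\end{proof}

\begin{rmk}
The Einstein metric on $S^a\times S^a$ with $Ric=(2a-1)g$ has volume ratio
$$
\Big(\frac{a-1}{2a-1}\Big)^a\frac{\Vol(S^a)^2}{\Vol(S^{2a})},
$$
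which tends to $\sqrt{2/e}$ by Stirling's formula. So the optimal gap valid in all dimensions lies between $\frac1{750}$ and $1-\sqrt{2/e}$. Its exact value remains open.
\end{rmk}

Theorem \ref{sphere} applies in particular to Sasaki-Einstein manifolds. In dimension $2n+1$, the gap conjecture of Spotti and Sun \cite{SS} predicts that their volume ratio is at most $2(\frac n{n+1})^{n+1}$, apart from the sphere. Our bound is weaker than this, but it is likewise uniform in $n$. We restate it in the setting of \cite{DLR}, writing $Y_{CR}$ for the CR Yamabe constant.

\begin{cor}
Let $M$ be a compact Sasakian pseudo-Einstein manifold of dimension $2n+1\ge5$ with positive pseudo-Hermitian scalar curvature. Assume that
$$
Y_{CR}(M)\ge\Big(\frac{749}{750}\Big)^{\frac1{n+1}}Y_{CR}(S^{2n+1}).
$$
Then $M$ is D-homothetic to $S^{2n+1}$.
\end{cor}

\begin{proof}
The pseudo-Hermitian scalar curvature is constant. After a D-homothety it equals that of the standard sphere, and the Webster metric is then Einstein with $Ric=2n\,g$ (cf. \cite[Section 2]{DLR}). Constant functions minimize the CR Yamabe quotient of the sphere \cite{JL}. Using them as test functions on $M$, we get
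$$
Y_{CR}(M)\le\Big(\frac{\Vol(M)}{\Vol(S^{2n+1})}\Big)^{\frac1{n+1}}Y_{CR}(S^{2n+1}).
$$
By Theorem \ref{sphere}, $M$ is simply connected and has constant curvature one. The conclusion follows from Tanno's classification of Sasakian space forms \cite{Ta}.
\end{proof}

\end{document}
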